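# Almost-everywhere regularity of immiscible fluid interfaces with arbitrary surface tensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that energy-minimizing configurations of finitely many immiscible fluids have real-analytic interfaces outside a closed set of zero area. This holds in every dimension, with volume constraints and gravity, and for all surface tensions satisfying the triangle inequality. Strict triangle inequalities are not needed. Any analytic bulk potentials are allowed, and the result fails for $C^\infty$ potentials. For rough potentials we prove a layered $C^{1,\alpha}$ structure theorem, which removes the non-collinearity hypothesis from the theorem of Cristoferi and Fonseca on color image reconstruction.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be open, with $N=n+1\ge2$. Let $(\mathcal A,d)$ be a finite metric space of *phases*; $d(i,j)$ is the surface tension between $i$ and $j$. A *partition* is a map $u:\Omega\to\mathcal A$ whose level sets have locally finite perimeter. Put
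$$J_{ij}=\partial^*\{u=i\}\cap\partial^*\{u=j\},\qquad J=\bigcup_{i\ne j}J_{ij},\qquad \mu_u=\sum_{i<j}d(i,j)\,\mathcal H^n\llcorner J_{ij}.$$
Given potentials $V_i:\Omega\to\mathbb R$, the energy of $u$ in $O$ is $\mu_u(O)+\int_OV_u$.

A point is *regular* if, near it and up to a null set, $u$ is constant or consists of two phases separated by a real-analytic hypersurface. The other points form the relatively closed set $\operatorname{Sing}u$.

### Previous results

The triangle inequality is necessary and sufficient for lower semicontinuity of the energy [AB, W1]. The regularity theory has needed more.

* Almgren [A] proved almost-everywhere regularity under a stronger condition on the tensions. White announced it [W1], and Leonardi proved it [Le], under **strict** triangle inequalities. Cristoferi and Fonseca [CF] added rough bulk terms, again assuming strictness.
* Equality is the case of complete wetting, where layers of other phases can be inserted in a flat interface at no cost. White [W3] showed, for flat chains, that strictness is necessary for the usual $\varepsilon$-regularity theorem. Without it, the general theory gives a dense open regular set [DZ, W3].
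* Special degenerate energies that split into sums of perimeters are treated in [N, We, MNR].
* The preprints [O] prove that a stationary integral $n$-varifold has singular set of dimension at most $n-1$. This covers commensurable tensions with no potentials and no volume constraints.

### New results

Call $u$ a *local minimizer* if each point lies in a ball $O\Subset\Omega$ such that, for some $\Lambda\ge0$,
$$\mu_u(O)+\int_OV_u\le\mu_v(O)+\int_OV_v+\Lambda|\{u\ne v\}|^2\quad\text{whenever }\{u\neq v\}\Subset O.\tag{1}$$

**Theorem 1.** *Let $(\mathcal A,d)$ be any finite metric space and let the $V_i$ be real analytic. Every local minimizer satisfies $\mathcal H^n(\operatorname{Sing}u)=0$.*

**Corollary 2.** *The same holds if $\Omega$ is connected and $u$ minimizes the energy among compactly supported modifications that preserve the volume of each phase. In particular, it holds for all least-energy immiscible fluid clusters, with or without gravity.*

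Analyticity cannot be replaced by smoothness. Write points as $(x,y)\in\mathbb R^n\times\mathbb R$, and for a function $m(x)$ set
$$\nu_m=\frac{(-\nabla m,1)}{\sqrt{1+|\nabla m|^2}},\qquad \mathsf Hm=-\operatorname{div}\nu_m.$$
Take a smooth $m\ge0$ whose zero set is nowhere dense and has positive measure. Let $\mathcal A=\{0,1,2\}\subset\mathbb R$, $V_0=V_1=0$ and $V_2=-\mathsf Hm$. Then $u=1_{\{y>0\}}+1_{\{y>m\}}$ is minimizing, because $\nu_0$ and $\nu_m$ calibrate its two superlevel sets. Every point of $\{m=0\}\times\{0\}$ is singular.

For rough data one must therefore allow touching sheets. We assume only that, for some $\Gamma\ge 0$ and all balls $O\Subset\Omega$,
$$\mu_u(O)\le\mu_v(O)+\int_{\{u\ne v\}}\Gamma\quad\text{whenever }\{u\neq v\}\Subset O.\tag{2}$$

**Theorem 3.** *Let $\mathcal A$ be any finite subset of a Euclidean space. Let $u$ satisfy (2) with $\Gamma\in L^\gamma_{\rm loc}$, $N<\gamma\le\infty$, and put $\alpha=\frac12(1-N/\gamma)$. Near each point outside a relatively closed set of dimension at most $N-2$, either $u$ is constant, or its phases are the layers between finitely many ordered $C^{1,\alpha}$ graphs $f_1\le\dots\le f_l$.*

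Minimizers of the color model of [CF] satisfy (2) with $\Gamma=C(1+|f|^{p-1}+|L(f\cdot e)|^{p-1})$, in their notation. Theorem 3 and Lemma 4 therefore give their regularity conclusions without their hypothesis (H3), throughout the range $q>N(p-1)$ where their Hölder exponent is positive.

In Theorem 1 we do not prove a dimension bound. In the special case covered by [O], that result is stronger. We do not use it.

### Method

We describe a nearly flat interface by its mean height and the thicknesses of its wetting layers. This gives a map into a polyhedral cone.

Section 4 proves an approximation theorem with superlinear error, of the type due to Almgren and De Lellis–Spadaro [DS]. Its proof combines Lipschitz truncation with Gehring's iteration, in the spirit of [Lw]. Section 5 shows that at almost every point the interface is approximated to infinite order by scale-dependent classical solutions; compare [BDF].

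It remains to prove unique continuation. For area-minimizing currents and a fixed comparison surface, this was done in [BD]. Our comparison surface changes with the scale. We avoid a center manifold by selecting one range of scales on which a single surface suffices. There we apply a Carleman inequality with a convexified weight. Like Almgren's frequency formula, it uses only inner and outer variations.

Standard facts on $BV$ functions and slicing are taken from [AFP]. Balls in $\mathbb R^N$ and $\mathbb R^n$ are written $\mathbf B_r$ and $B_r$.

## 2. Elimination, Theorem 3 and Corollary 2

For $a,b\in\mathcal A$ put
$$\sigma=d(a,b),\qquad I=\{i:d(a,i)+d(i,b)=\sigma\},\qquad\rho_i=\tfrac12\big(d(a,i)-d(b,i)+\sigma\big).$$
Then $0\le\rho_i\le\sigma$, $\rho_i=d(a,i)$ on $I$, and $|\rho_i-\rho_j|\le d(i,j)$. Equality in the last inequality forces $d(a,i)+d(b,i)=d(a,j)+d(b,j)$. So it is strict when exactly one of $i,j$ lies in $I$.

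Call $i,j\in I$ *comparable* if $|\rho_i-\rho_j|=d(i,j)$. A *chain* is a set of pairwise comparable phases.

**Lemma 4.** *Suppose (2) holds in $O$ with $\Gamma\in L^N(O)$, and $I$ is a chain (the case $a=b$ is allowed). There is $\varepsilon>0$ such that, for all small balls $\mathbf B_r\Subset O$, the bound $|\mathbf B_r\cap\{u\notin I\}|\le\varepsilon r^N$ implies $u\in I$ a.e. in $\mathbf B_{r/2}$.*

*Proof.* List $I$ as $c_0,\dots,c_l$ in increasing order of $\rho$. For $t\in(0,1)$ and $s\in[0,\sigma]$, let $R_t(s)=c_k$, where $k$ counts the $j\ge1$ with $s>(1-t)\rho_{c_{j-1}}+t\rho_{c_j}$. Then
$$R_t(\rho_c)=c\quad(c\in I),\qquad\int_0^1d(R_t(s),R_t(s'))\,dt=|s-s'|.\tag{3}$$
Let $S=\{u\notin I\}$ and $v(s)=|S\cap\mathbf B_s|$. Replace $u$ by $R_t(\rho_u)$ in $\mathbf B_s$, and average (2) over $t$. The strict inequality above gives, for a.e. $s<r$,
$$c\operatorname{Per}(S;\mathbf B_s)\le Cv'(s)+\|\Gamma\|_{L^N(\mathbf B_r)}v(s)^{n/N}.$$
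For small $r$, the isoperimetric inequality yields $(v^{1/N})'\ge c$ wherever $v>0$. Integrate over $(r/2,r)$. ∎

The case $a=b$ shows that the points of density one of each phase form an open set. With the relative isoperimetric inequality, it also gives $\mu_u(\mathbf B_r)\ge cr^n$ for small balls centered on $\operatorname{spt}\mu_u$. Hence
$$\mathcal H^n(\operatorname{spt}\mu_u\setminus J)=0.\tag{4}$$
These facts apply to (1), which implies (2) with bounded $\Gamma$.

**Proof of Theorem 3.** In a ball of radius $r$, the error in (2) is at most $Cr^{n+2\alpha}$. Comparison with cones shows that $r^{-n}\mu_u(\mathbf B_r)+C'r^{2\alpha}$ is nondecreasing. By lower semicontinuity and the usual cut-and-paste argument, blow-ups subconverge, together with their energy measures, to minimizing cones.

By Federer–Almgren stratification [W2], every point of $\operatorname{spt}\mu_u$ outside a set of dimension at most $N-2$ has a blow-up invariant along a hyperplane. By the lower density bound, this blow-up consists of two half-spaces with phases $a\ne b$.

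In Euclidean space $I=\mathcal A\cap[a,b]$ is a chain, so Lemma 4 gives $u\in I$ near such a point. Put $F_j=\{\rho_u\ge\rho_{c_j}\}$ and $\sigma_j=\rho_{c_j}-\rho_{c_{j-1}}$. Then $\mu_u=\sum\sigma_j|D1_{F_j}|$.

Given a local modification $F$ of $F_j$, test (2) with $R_t(\rho_u+\sigma_j(1_F-1_{F_j}))$ and average using (3). This gives
$$\sigma_j\operatorname{Per}(F_j;\mathbf B_r)\le\sigma_j\operatorname{Per}(F;\mathbf B_r)+Cr^{n+2\alpha}.$$
By Tamanini's theorem [T], such a set has $C^{1,\alpha}$ boundary near any point where it has a half-space as a blow-up. The $F_j$ are nested and have the same half-space as a blow-up, so their boundaries are ordered graphs. Finally, the set of points having this local description is open. ∎

**Theorem 1 implies Corollary 2.** Discard phases of zero volume and fix $\mathbf x\in\Omega$. On smooth fields $X$ compactly supported in $\Omega\setminus\{\mathbf x\}$, the map $X\mapsto(\int_{\{u=i\}}\operatorname{div}X)_i$ is onto $\{\xi:\sum\xi_i=0\}$. Otherwise a nonconstant function of $u$ would have zero derivative on a connected open set.

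By the inverse function theorem, a smooth family of diffeomorphisms supported away from a small ball $O\ni\mathbf x$ realizes every small volume change $-\xi$. Its energy cost is $\sum\pi_i\xi_i+O(|\xi|^2)$ for some constants $\pi_i$. Using this family to restore the volumes of a competitor gives (1) in $O$, with potentials $V_i+\pi_i$. ∎

## 3. Set-up for Theorem 1

### 3.1. Choice of the point

Work in a ball where (1) holds. Fix $a\ne b$ and put
$$P=I\setminus\{a,b\},\qquad h=(V_b-V_a)/\sigma,\qquad q_i=V_i-V_a-\rho_ih.$$
By (4), it suffices to show that $\mathcal H^n$-a.e. point of $J_{ab}$ is regular. Take the point as the origin, with the normal $\nu$ into phase $b$ equal to $e_y$ there. Outside a null set of points,
$$\mathcal H^n((J\setminus J_{ab})\cap\mathbf B_r)+\int_{J_{ab}\cap\mathbf B_r}|\nu-e_y|^2=o(r^n).\tag{5}$$
By Lemma 4 for single phases, near $0$ the support of $\mu_u$ lies in a region $|y|\le o(|x|)$. We have $u=a$ below this region and $u=b$ above it.

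Call $m$ a *solution* if $\mathsf Hm+h(x,m(x))=0$. Discarding another null set of points, we may assume one of the following.

* **Case I.** Each $q_i$, $i\in P$, that vanishes at $0$ vanishes identically.
* **Case II.** There is an analytic graph $\Sigma=\{y=m_\Sigma(x)\}$, tangent to $\{y=0\}$ at $0$, in which $J_{ab}\cap\Sigma$ has density one at $0$. Each of the functions $q_i(x,m_\Sigma)$ and $\mathsf Hm_\Sigma+h(x,m_\Sigma)$ that vanishes at $0$ vanishes near $0$.

Indeed, if $q_i\not\equiv0$, its zero set is covered by the countably many analytic hypersurfaces $\{\partial^\beta q_i=0,\ \nabla\partial^\beta q_i\ne0\}$. On each of them, almost every point of $J_{ab}$ is a density point. Also, an analytic function on such a hypersurface vanishes near almost every one of its zeros.

Put $P_+=\{i\in P:q_i(0)>0\}$. We work in a fixed small cylinder about $0$ on which $q_i\ge c>0$ for $i\in P_+$. All graphs and modifications below lie in this cylinder. We extend vertical slices by $a$ below it and by $b$ above it.

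### 3.2. Slices

Define the mean height and the thicknesses
$$Z(x)=\int\big(1_{\{y>0\}}-\rho_{u(x,y)}/\sigma\big)\,dy,\qquad\theta_i(x)=|\{y:u(x,y)=i\}|\quad(i\in P).$$
For a reference function $m\in C^2$, put $U=U_m=(Z-m,\theta)$.

A vertical slice is *geodesic* if the sum of $d$ over its jumps equals $\sigma$. It then runs through a chain in increasing order of $\rho$. Geodesic slices are parametrized, through their mean height and thicknesses, by the cone
$$\mathcal X=\{(z,\theta)\in\mathbb R\times[0,\infty)^P:\operatorname{supp}\theta\text{ is a chain}\}.$$
There is a Lipschitz retraction $\Pi:\mathbb R\times\mathbb R^P\to\mathcal X$. It fixes $z$ and replaces $\theta_i$ by
$$\Big(\theta_i-\sum_{j\text{ not comparable with }i}\theta_j^+\Big)^+\le\theta_i^+.$$

For $\xi=(z,\theta)$ define $\iota\xi\in L^2(0,\sigma)$, linearly in $\xi$, by
$$\iota\xi(s)=z+\sum_{i\in P}\theta_i\big(1_{\{s>\rho_i\}}-1+\rho_i/\sigma\big).$$
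The sum has mean zero, and $\iota$ is injective on the subspace associated with each chain.

In the slice with parameter $\xi\in\mathcal X$, the set $\{\rho>s\}$ is $\{y>\iota\xi(s)\}$. Each phase occupies an interval whose finite endpoints are linear in $\xi$. So the slices $\xi,\xi'$ differ on a set of measure at most $C|\xi-\xi'|$, contained in $\{|y|\le C(|\xi|+|\xi'|)\}$.

For a Lipschitz map $g$ into $\mathcal X$, let $u_g$ be the partition whose slice over $x$ is $g(x)$, translated by $m(x)$.

### 3.3. The excess

For a partition $v$ and a Borel set $S\subset\mathbb R^n$, put
$$e_m^v(S)=\mu_v(S\times\mathbb R)-\int_{S\times\mathbb R}\nu_m\cdot D\rho_v\ \ge0,\qquad e_m=e_m^u.$$
Let $A(x)$ be the Hessian of $\mathsf a(p)=\sqrt{1+|p|^2}$ at $p=\nabla m(x)$, and set
$$Q(\nabla g)=\tfrac12\int_0^\sigma A\nabla(\iota g)\cdot\nabla(\iota g)\,ds.$$
Since the gradient of a thickness vanishes a.e. on its zero set, $Q(\nabla g)$ is comparable to $|\nabla g|^2$ a.e. There is no cross term in $Q$ between mean height and thicknesses.

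**Lemma 5.** *With constants depending on bounds for $|\nabla m|$ and $|\nabla m'|$:*

1. $\mu_u(S\times\mathbb R)\le C(|S|+e_m(S))$ *and* $|DU|(S)\le C\big(e_m(S)+\sqrt{|S|e_m(S)}\big)$.
2. *The non-geodesic slices over $S$ have measure at most $Ce_m(S)$.*
3. $\int_S|\nabla m-\nabla m'|^2\le C(e_m+e_{m'})(S)$ *and* $e_{m'}(S)\le Ce_m(S)+C|S|\sup|\nabla m-\nabla m'|^2$.
4. *The measure $e_m^{u_g}$ is absolutely continuous. Its density is at most $C|\nabla g|^2$ and equals $Q(\nabla g)+O(|\nabla g|^3)$.*
5. *If $u$ and $v$ have the same slices over $S$, the absolutely continuous parts of $e_m^u$ and $e_m^v$ agree on $S$.*

*Proof.* On $J_{ij}$, with $\nu$ pointing into $j$, the excess integrand is $d(i,j)-(\rho_j-\rho_i)\nu\cdot\nu_m$. It dominates a multiple of each of
$$|\nu_x+\nu_y\nabla m|^2\qquad\text{and}\qquad d(i,j)|\nu_y|-(\rho_j-\rho_i)\nu_y.$$
For the first, use the lower bound $d(i,j)(1-|\nu\cdot\nu_m|)$. For the second, assume $\rho_j\ge\rho_i$. The claim is immediate if $\nu_y\ge0$, and otherwise $\nu\cdot\nu_m\le1-c$.

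The components of $DU$ are the projections of $(D_x+\nabla m\,D_y)$ applied to $-\rho_u/\sigma$ and $1_{\{u=i\}}$. Hence $|DU|(S)^2\le Ce_m(S)\mu_u(S\times\mathbb R)$. Projecting the definition of $e_m$ gives $\mu_u(S\times\mathbb R)\le e_m(S)+C|S|+C|DU|(S)$. These prove 1.

The integral of the second expression is $\int_S(\text{cost of the slice}-\sigma)\,dx$. Since $\mathcal A$ is finite, non-geodesic slices cost at least $\sigma+c$. This proves 2.

With $\nu$ the direction of $D\rho_u$, the measure $e_m$ is the projection of
$$(\mu_u-|D\rho_u|)+\tfrac12|\nu-\nu_m|^2|D\rho_u|.$$
The projection of $|D\rho_u|$ is at least $\sigma\,dx$. Together with 1, this gives 3.

The jump set of $u_g$ lies in finitely many Lipschitz graphs, and by slicing almost every jump joins comparable phases. So $\mu_{u_g}=|D\rho_{u_g}|$. By the coarea formula, the density in 4 is
$$\int_0^\sigma\big[\mathsf a(\nabla m+\nabla\iota g)-\mathsf a(\nabla m)-D\mathsf a(\nabla m)\cdot\nabla\iota g\big]ds.$$
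Taylor's formula gives 4.

Finally, the absolutely continuous part of the excess comes from the part of the jump set where $\nu_y\neq0$. That part and its traces are determined by the slices, which proves 5. ∎

### 3.4. Minimality and scaling

Put
$$F^v(x)=\sum_{i\in P_+}\int_{\{y:\,v(x,y)=i\}}q_i\,dy,\qquad\bar e^v_m=e^v_m+F^v\,dx,\qquad p_i=q_i1_{\{i\notin P_+\}}+\rho_i(h+\mathsf Hm).$$
We write $\bar e=\bar e_m=\bar e_m^u$. After integration by parts, (1) becomes, for modifications compactly supported over a ball $B$,
$$\bar e(B)\le\bar e^v_m(B)+\int(p_v-p_u)+\Lambda|\{u\ne v\}|^2.\tag{6}$$
Define the scale-invariant quantities
$$\operatorname{Exc}(m,r)=r^{-n}\bar e_m(B_r)+\Big(r^{-n-1}\int_{B_r}|U_m|\Big)^2,\qquad\beta(m,r)=r\max_{i\in I}\sup_{B_r}|p_i(x,m(x))|.$$

By (5) and Lemma 5:

* $\operatorname{Exc}(m,r)\to0$ as $r\to0$ if $m(0)=0$ and $\nabla m(0)=0$.
* $\theta=0$ on a set of density one at $0$. In Case II the same holds for $U_{m_\Sigma}$, because a geodesic slice with an $a$–$b$ jump has no other jump.
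* If $\operatorname{Exc}(m,r)=0$ for a solution $m$, then $u=a$ below its graph and $u=b$ above. Solutions are analytic, so $0$ is regular.

**Assume from now on that $0$ is singular.** Then $\operatorname{Exc}(m,r)>0$ for all solutions $m$. We will reach a contradiction.

*Rescaling by $R$* replaces $u,m,V_i$ by $u(R\,\cdot)$, $m(R\,\cdot)/R$, $RV_i(R\,\cdot)$. It replaces $\Lambda$ by $\Lambda R^{n+2}$, which is at most $R$ for small $R$. Write
$$G_+(g)=F^{u_g},\qquad G_0(g)=\int(p_{u_g}-p_{u_0})\,dy.$$
After rescaling, for bounded maps, $G_+(g)$ is comparable to $R$ times the total thickness of the phases in $P_+$. Also
$$|G_0(g)-G_0(g')|\le C\big(\beta(m,R)+R^2|g|+R^2|g'|\big)|g-g'|.\tag{7}$$

## 4. Approximation with superlinear error

**Proposition 6.** *For each $K$ there are $\delta,C>0$ with the following property. Let $R,E>0$ be small, with $E\ge\operatorname{Exc}(m,R)+\beta(m,R)^2$. Rescale by $R$ and suppose $\|\nabla m\|_{C^{1,1/2}(B_1)}\le K$. Then there are $s\ge1-E^\delta$, a Lipschitz map $f:B_s\to\mathcal X$ and a Borel set $\mathcal K\subset B_s$ such that:*

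**(a)** *$u=u_f$ over $\mathcal K$, and the projection of $\mu_u$ is absolutely continuous on $\mathcal K$.*

**(b)** *$\|f\|_{W^{1,\infty}}^2+\sup G_+(f)\le CE^{4/5}$, and $\int(|f|^2+|\nabla f|^2+G_+(f))\le CE$.*

**(c)** *$\bar e(B_s\setminus\mathcal K)+E^{4/5}|B_s\setminus\mathcal K|+\|U-f\|_{L^1(B_s)}^2\le E^{1+\delta}$.*

**(d)** *Put $\mathcal J(g)=\int_{B_s}Q(\nabla g)+G_+(g)+G_0(g)$. For every Lipschitz $g:B_s\to\mathcal X$ with $|g|\le1$ and $g=f$ on $\partial B_s$,*
$$\mathcal J(f)\le\mathcal J(g)+C\int\big(|\nabla g|^3+R|g-f|^2\big)+E^{1+\delta}.$$

In particular, by Lemma 5, for every $r\le s$,
$$\bar e(B_r)\ \text{ and }\ \int_{B_r}\big(|\nabla f|^2+G_+(f)\big)\ \text{ are comparable up to an additive }CE^{1+\delta}.\tag{8}$$

*Proof.* We use the following form of the Sobolev–Poincaré inequality, valid for functions vanishing on at least half of a ball:
$$\|v\|_{L^1}\le C|\{v\ne0\}|^{1/n}\textstyle\int|Dv|,\qquad\|v\|_{L^2}\le C|\{v\ne0\}|^{1/n}\|\nabla v\|_{L^2}.\tag{9}$$

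*Step 1: truncations.* Let $\kappa^2$ be the density of the absolutely continuous part of $\bar e$. Let $D_t$ be the union of $\{\kappa>t\}$ and a fixed null set carrying the singular part of the projection of $\mu_u$. By Lemma 5, $|DU|\le C(\kappa\,dx+\bar e)$. Moreover, for a constant $t_*\in(0,1]$, almost every slice outside $D_{t_*}$ is geodesic.

Let $B'=B_{s'}$ with $\frac12\le s'\le1$, and let $E^{9/20}\le t\le t_*$. Off $D_t$ we have $|DU|\le Ct\,dx$. So the maximal function of $|DU|\llcorner B'$ is at most $Ct$ outside a set of measure $Ct^{-1}|DU|(D_t\cap B')$. Remove this set, $D_t$ and a null set from $B'$. On the remaining set $\mathcal K_t$ the map $U$ is $Ct$-Lipschitz, and
$$t^2|B'\setminus\mathcal K_t|\le Ct\int_{D_t\cap B'}\kappa+CtE\le CE.\tag{10}$$

Extend $U$ from $\mathcal K_t$ componentwise, truncate the components in $P_+$ from above at $Ct^2/R$, and apply $\Pi$. This gives a $Ct$-Lipschitz map $f_t:B'\to\mathcal X$ with $u=u_{f_t}$ over $\mathcal K_t$.

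On $\mathcal K_t$ we have $|\nabla f_t|\le C\kappa$, so $\int|\nabla f_t|^2\le CE$. By (9),
$$\|U-f_t\|_{L^1}\le C(E/t^2)^{1/n}E^{1/2}.$$
Since $\|U\|_{L^1}\le E^{1/2}$, it follows that $\int|f_t|^2\le CE$ and $|f_t|\le Ct$. Also $G_+(f_t)\le Ct^2$ and $\int G_+(f_t)\le CE$.

Let $f_*,\mathcal K_*$ be obtained with $t=t_*$ and $B'=B_1$. Put $v(x)=|\{y:u\ne u_{f_*}\}|$. The measure $|Dv|$ is bounded by a multiple of the projection of $\mu_u+\mu_{u_{f_*}}$. It vanishes on $\mathcal K_*$, where it is absolutely continuous and $v=0$. Since $|B_1\setminus\mathcal K_*|\le CE$, Lemma 5(1) gives $|Dv|(B_1)\le CE$. By (9), $\int v\le CE^{1+1/n}$.

*Step 2: comparison.* Put $\eta=1/(25n)$ and $\ell=E^{2\eta}$. By pigeonholing, choose $s\in[1-2E^\eta,1-2\ell]$ with
$$\int_{B_{s+2\ell}\setminus B_s}\big(|\nabla f_*|^2+G_+(f_*)\big)\le CE^{1+\eta}.$$
Choose $s'\in(s+\ell,s+2\ell)$ such that the traces of $u$ over $\partial B_{s'}$ equal its restriction and $\int_{\partial B_{s'}}v\le CE^{1+\eta}$. From now on $B'=B_{s'}$.

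Let $g:B'\to\mathcal X$ be Lipschitz, with $|g|\le C$ and $g=f_*$ near $\partial B'$. Replacing $u$ by $u_g$ over $B'$ in (6) gives
$$\bar e(B')\le\bar e_m^{u_g}(B')+\int_{B'}\big(G_0(g)-G_0(f_*)\big)+CR\|g-f_*\|_{L^2}^2+CE^{1+\eta}.\tag{11}$$

Let $E^{9/20}\le t\le E^{2/5}$. Replace $\mathcal K_t$ by $\mathcal K_t\cap\mathcal K_*$, which preserves (10). Then $|B'\setminus\mathcal K_t|\le CE^{1/10}$, so (9) gives $\|f_t-f_*\|_{L^2}^2\le CE^{1+5\eta}$.

Take a cutoff $\chi$ equal to $1$ on $B_s$ and $0$ off $B_{s+\ell}$, with $|\nabla\chi|\le C/\ell$. Put $g_t=\Pi(\chi f_t+(1-\chi)f_*)$. Then $u_{g_t}=u$ over $\mathcal K_t$, and
$$\bar e_m^{u_{g_t}}(B'\setminus\mathcal K_t)\le Ct^2|B'\setminus\mathcal K_t|+CE^{1+\eta}.\tag{12}$$
By (7), $\int|G_0(g_t)-G_0(f_*)|+\|g_t-f_*\|_{L^2}^2\le CE^{1+\eta}$.

Use $g_t$ in (11). The contributions of $\mathcal K_t$ cancel by Lemma 5(5). With $\Psi(t)=\bar e(D_t\cap B')$, (10) and (12) give
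$$\Psi(t)\le\bar e(B'\setminus\mathcal K_t)\le C_1t\int_{D_t\cap B'}\kappa+CE^{1+\eta},\tag{13}$$
where we may assume $C_1\ge1$.

*Step 3: iteration.* Let $k=2C_1$. Splitting the integral at $\kappa=kt$ shows that
$$t\int_{D_t\cap B'}\kappa\le\Psi(t)-\Psi(kt)+\Psi(t)/k.$$
Hence $\Psi(kt)\le(1-1/k)\Psi(t)+CE^{1+\eta}$. Between $E^{9/20}$ and $E^{2/5}$ this can be iterated $c\log(1/E)$ times. So $\Psi(E^{2/5})\le CE^{1+2\delta}$ for some $\delta\in(0,\eta/2)$.

Take $t=E^{2/5}$, $f=f_t|_{B_s}$ and $\mathcal K=\mathcal K_t\cap B_s$. Since $t\int_{D_t\cap B'}\kappa\le\Psi(t)$, the left sides of (10) and (12), and $\bar e(B'\setminus\mathcal K_t)$, are all at most $CE^{1+2\delta}$. With Step 1 this proves (a)–(c).

For (d), extend $g$ by $g_t$ and use (11). The contributions of $\mathcal K_t\setminus B_s$ cancel. On $\mathcal K$ we have $\bar e=\bar e_m^{u_f}$. Off $\mathcal K_t$ the excess of $u_{g_t}$ is bounded by (12). Now apply Lemma 5(4) and $\int|\nabla f|^3\le CE^{7/5}$. ∎

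## 5. Decay to infinite order

Write $f=(z,\vartheta)$ for the map of Proposition 6.

**Lemma 7.** *In Proposition 6, suppose $m$ is a solution. Suppose also that either $E\ge R^2$, or $q_i\equiv0$ for all $i\in P\setminus P_+$. Then, for some $\delta'=\delta'(K)>0$, there is a solution $m'$ on $B_{s_1}$, $s_1=1-E^{\delta'}$, such that $\|m'-m\|_{C^{2,1/2}}\le E^{9/20}$ and, for $r\le s_1$,*
$$\bar e_{m'}(B_r)\le C\int_{B_r}\big(|\nabla\vartheta|^2+G_+(f)\big)+E^{1+\delta'},\qquad\int_{B_r}|U_{m'}|\le\int_{B_r}|\vartheta|+E^{(1+\delta')/2}.$$

*Proof.* Put $h_y=\partial_yh(x,m(x))=O(R^2)$. Since $m$ is a solution,
$$G_+(g)+G_0(g)=\int q_{u_g}\,dy-\tfrac12h_y\|\iota g\|^2_{L^2(0,\sigma)}+O(|g|^3).$$
The form $\mathcal B(v)=\int(A\nabla v\cdot\nabla v-h_yv^2)$ is coercive on $W_0^{1,2}(B_s)$. Let $\zeta$ solve $\operatorname{div}(A\nabla\zeta)+h_y\zeta=0$ with $\zeta=z$ on $\partial B_s$. Linear estimates give
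$$\|\zeta\|_{W^{1,2}}\le CE^{1/2},\qquad\|\zeta\|_{L^\infty}+\|\zeta\|_{W^{1,n+3}}\le CE^{2/5}.$$
By approximation in $W^{1,n+3}$, we may use $g=(\zeta,\vartheta)$ in (d).

Replacing $z$ by $\zeta$ translates the layers. So $\int q_{u_g}dy$ changes by at most $CR^2|z-\zeta|\sum_{q_i\not\equiv0}\vartheta_i$. After integration in $x$, the indices in $P_+$ contribute at most $CE^{7/5}$. The others are absent or contribute at most $CR^2E\le CE^2$. Since $\mathcal B(z)-\mathcal B(\zeta)=\mathcal B(z-\zeta)$, (d) yields
$$\|z-\zeta\|_{W^{1,2}}^2\le CE^{1+\delta}.$$

For small $\delta'$, interior Schauder estimates give $\|\zeta\|_{C^{2,1/2}(B_{s_1})}\le\frac12E^{9/20}$. The equation for $\zeta$ is the linearization of the equation for $m$. The contraction principle, with zero Dirichlet data for the correction, therefore gives a solution $m'$ with $\|m'-m-\zeta\|_{C^{2,1/2}(B_{s_1})}\le CE^{9/10}$.

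Over $\mathcal K$, the partition $u$ is described relative to $m'$ by $(z+m-m',\vartheta)$. There we use Lemma 5(4),(5). Off $\mathcal K$, Lemma 5(3) and (c) bound $\bar e_{m'}$ by $CE^{1+\delta}+CE^{1/5}E^{9/10}$. The $L^1$ estimate follows from (c) and the bound on $z+m-m'$. ∎

**Lemma 8.** *In Case I assume the hypotheses of Lemma 7. In Case II assume those of Proposition 6 with $m=m_\Sigma$, and put $m'=m_\Sigma$. Then, in the original variables, $\operatorname{Exc}(m',R/2)=o(E)$ as $R,E\to0$ with $K$ fixed.*

*Proof.* Put $\tilde f=(0,\vartheta)$ in Case I and $\tilde f=f$ in Case II. By §3.4 and (c), $\tilde f$ vanishes outside a set of measure $o(1)$. So $\int|\tilde f|^2=o(E)$ by (9).

Divide $B_{3/4}\setminus B_{1/2}$ into $j$ annuli of equal width. On one of them, $\int(|\nabla f|^2+G_+(f))\le CE/j$. Let $\chi$ be a cutoff that falls from $1$ to $0$ across this annulus. Using $g=f-\chi\tilde f$ in (d), together with (7), gives
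$$\int_{B_{1/2}}\big(|\nabla\tilde f|^2+G_+(f)\big)\le CE/j+j^3o(E).$$
As $j$ is arbitrary, the left side is $o(E)$. Conclude by Lemma 7 in Case I, and by (8) and (c) in Case II. ∎

**Proposition 9.** *We have $q_i(0)\ge0$ for all $i\in P$. In Case II, $m_\Sigma$ is a solution near $0$. There are radii $r_k=2^{-k}r_0$ and solutions $m_k$ on $B_{r_k}$, equal to $m_\Sigma$ in Case II, such that*
$$\|\nabla m_k\|_{C^{1,1/2}(B_{r_k})}\le K_0,\qquad|\nabla m_k|\le Cr_k,\qquad\operatorname{Exc}(m_k,r_k)=O(r_k^j)\ \text{ for every }j.$$

*Proof.* In Case I, start from a local solution $m_0$ with $m_0(0)=0$ and $\nabla m_0(0)=0$, given by Cauchy–Kovalevskaya. In Case II take $m_0=m_\Sigma$. Choose $r_0$ small and iterate Lemma 8 with
$$E_k=\operatorname{Exc}(m_k,r_k)+C_0r_k^2.$$
Here $C_0\ge1$ is chosen so that $\beta(m_k,r_k)^2\le C_0r_k^2$.

Inductively $E_{k+1}\le E_k/2$, and the rescaled norms of $\nabla m_k$ stay below $1+\sum E_k^{9/20}\le2$. So the iteration continues indefinitely, and $\operatorname{Exc}(m_{k+1},r_{k+1})=o(E_k)$. It follows that $\operatorname{Exc}(m_k,r_k)=o(r_k^2)$.

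Apply Proposition 6 with $R=r_k$ and $E=E_k$. By (8) and (c), $\|f\|_{W^{1,2}}=o(R)$. Let $\varrho$ be the value at $0$ of $\mathsf Hm_k+h(x,m_k)$ before rescaling. It does not depend on $k$, and it is zero in Case I. With the unrescaled values $q_i(0)$, put
$$\mathcal L(z,\theta)=\sum_{i\in P}q_i(0)\theta_i-\sigma\varrho z.$$
After rescaling, $G_+(g)+G_0(g)=R\mathcal L(g)+O(R^2|g|)$.

Fix $\xi\in\mathcal X$ and $0\le\varphi\in C_c^\infty(B_{1/2})$ with $\int\varphi=1$. Use $g=\Pi(f+R\varphi\xi)$ in (d), noting that $\|g-R\varphi\xi\|_{L^2}=o(R)$. Dividing by $R^2$ and letting $k\to\infty$ gives $0\le\mathcal L(\xi)+C|\xi|^2$. Since $\mathcal X$ is a cone, $\mathcal L\ge0$ on $\mathcal X$. Thus $q_i(0)\ge0$ and $\varrho=0$.

By §3.1, in Case I we now have $q_i\equiv0$ for $i\in P\setminus P_+$, so $\beta=0$ for every solution. In Case II, $m_\Sigma$ is a solution and $\beta(m_\Sigma,r)=0$ for small $r$.

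Restart the iteration with $E_k=\operatorname{Exc}(m_k,r_k)$. Then $E_{k+1}/E_k\to0$, which is the asserted decay. In the original variables,
$$\|\nabla m_{k+1}-\nabla m_k\|_{C^{1,1/2}(B_{r_{k+1}})}\le r_k^{-3/2}E_k^{9/20}=O(r_k).$$
So the norms are bounded, and $\nabla m_k=v+O(r_k)$ on $B_{r_k}$ for a fixed vector $v$. Lemma 5(3) with $m'=0$ shows that $v=0$. ∎

## 6. Three lemmas for unique continuation

The first lemma removes thin layers at small cost. It uses the description of sticky particles by projection onto monotone functions; compare [NS].

**Lemma 10.** *There is a Lipschitz map $(\varepsilon,\xi)\mapsto\mathcal T_\varepsilon\xi$ from $[0,\infty)\times\mathcal X$ to $\mathcal X$, with $\mathcal T_0=\mathrm{id}$, such that*
$$\|\iota\mathcal T_\varepsilon\xi-\iota\mathcal T_{\varepsilon'}\xi'\|\le\|\iota\xi-\iota\xi'\|+C|\varepsilon-\varepsilon'|,\qquad\theta_i(\mathcal T_\varepsilon\xi)\le(\theta_i(\xi)-c\varepsilon)^+.$$

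*Proof.* Let $\phi$ be the $L^2(0,\sigma)$ projection of $\iota\xi(s)-\varepsilon s$ onto the convex cone of nondecreasing functions. Put $\Delta(r)=\int_0^r(\iota\xi-\varepsilon s-\phi)\,ds$. The optimality conditions give $\Delta\ge0$, with $\Delta=0$ on the support of $d\phi$.

On an interval where $\iota\xi$ is constant, $\Delta$ is strictly concave if $\varepsilon>0$, and hence positive in the interior. So $\phi$ is constant there. Thus $\phi=\iota\mathcal T_\varepsilon\xi$ for a unique point $\mathcal T_\varepsilon\xi$ whose chain is contained in that of $\xi$.

Let $c$ be the smallest gap between distinct values of $\rho$. If $\phi$ jumps at $r$, then $\Delta(r)=0\le\Delta(r\pm c)$. Therefore
$$\phi(r+)\le\iota\xi(r+)-\varepsilon(r+c/2),\qquad\phi(r-)\ge\iota\xi(r-)-\varepsilon(r-c/2).$$
This is the thickness bound.

The norm bound holds because the projection is 1-Lipschitz. It makes $\mathcal T$ Lipschitz on the cone of each chain. Any two points of $\mathcal X$ can be joined through $(z,\min(\theta,\theta'))$ within two such cones, so $\mathcal T$ is Lipschitz. ∎

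For $w\in W^{1,2}$ with values in a Euclidean space, the first variation of $\frac12\int A\nabla w\cdot\nabla w$ along $(1+\varepsilon\varphi)\,w\circ(\mathrm{id}+\varepsilon X)$ is
$$\mathcal S(\varphi,X)=\int A\nabla w\cdot\nabla(\varphi w)+A^{jk}\partial_jw\cdot\partial_lw\,\partial_kX^l-\tfrac12\operatorname{div}(A^{jk}X)\,\partial_jw\cdot\partial_kw.$$

**Lemma 11.** *There are small constants $c_0,c_1>0$ with the following property. Put $t=-\log|x|$. Let $\lambda$ be large and $0<\omega\le1$. On an annulus, let $W(t)$ and the symmetric $C^1$ matrix $A$ satisfy*
$$\lambda/4\le W'\le\lambda,\qquad W''=\lambda\omega,\qquad|A-\mathrm{Id}|+|x||\nabla A|\le c_0\omega.$$
*Let $\chi(t)\in[0,1]$ be a smooth cutoff supported there, with $|\chi'|\le C\lambda$ and $|\chi''|\le C\lambda^2$. Put $k=Ax\cdot x/|x|^2$ and*
$$X=-|x|^{2-n}e^{2W}\chi^2Ax,\qquad\varphi=|x|^{2-n}e^{2W}\chi\,\big(k\chi'+kW'\chi+c_1\omega\chi\big).$$
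*Then every $w\in W^{1,2}$ satisfies*
$$c\,\omega\int_{\{\chi=1\}}e^{2W}\big(|x|^2|\nabla w|^2+\lambda^2|w|^2\big)\frac{dx}{|x|^n}\le\mathcal S(\varphi,X)+C\lambda^3\int_{\{0<\chi<1\}}e^{2W}\big(|x|^2|\nabla w|^2+|w|^2\big)\frac{dx}{|x|^n}.$$

*Proof.* By density we may take $w$ smooth and scalar. With $\mathsf L=\operatorname{div}(A\nabla\cdot)$, we then have $\mathcal S=-\int\mathsf Lw\,(\varphi w+X\cdot\nabla w)\,dx$.

In the rest of the proof, derivatives and integrals refer to the cylinder $\mathbb R\times S^{n-1}$, whose measure is $dx/|x|^n$. Put $Y=A\nabla t$, which is the Euclidean field $-Ax$. Since $\nabla t$ is parallel, the covariant derivatives of $A$, $Y$ and $k$ are $O(c_0\omega)$. Direct computation gives
$$\mathcal Pv:=e^W|x|^2\mathsf L(e^{-W}v)=\operatorname{div}(A\nabla v)-(2W'+n-2)Yv+k\Xi v-W'(\operatorname{div}Y)v,$$
where $\Xi=W'^2+(n-2)W'-W''$. Note that $\Xi'\ge c\omega\lambda^2$.

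For compactly supported $v$, multiply by $-Yv$ and integrate. After integration by parts:

* the first and last terms contribute $O(c_0\omega)\int(|\nabla v|^2+\lambda^2v^2)$;
* the second term contributes a nonnegative amount;
* the third term contributes $\frac12\int\operatorname{div}(k\Xi Y)v^2$.

Hence
$$-\int\mathcal Pv\,Yv\ge c\omega\lambda^2\int v^2-Cc_0\omega\int(|\nabla v|^2+\lambda^2v^2).$$
Also $-\int\mathcal Pv\,v\ge\frac14\int|\nabla v|^2-C\lambda^2\int v^2$. Choosing first $c_1$ and then $c_0$ small gives
$$-\int\mathcal Pv\,(Yv+c_1\omega v)\ge c\omega\int(|\nabla v|^2+\lambda^2v^2).$$

Take $v=e^W\chi w$. The part $e^W|x|^2\chi\mathsf Lw$ of $\mathcal Pv$ contributes exactly $\mathcal S(\varphi,X)$. The remaining part vanishes a.e. outside $\{0<\chi<1\}$ and is at most $C\lambda^2e^W(|\nabla w|+|w|)$. The multiplier is at most $C\lambda e^W(|\nabla w|+|w|)$. This gives the claim. ∎

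The last lemma selects the scale.

**Lemma 12.** *Let $L:[t_1,\infty)\to[0,\infty)$, $t_1\ge1$, satisfy $L(t)/t\to\infty$. Put $\psi(t)=t-\sqrt t$. There is a sequence of pairs $(\lambda,\tau)$, with both entries tending to infinity, such that*
$$L(\tau)\ge(\lambda\tau)^{9/10},\qquad L(t)\ge L(\tau)-1+\lambda(\psi(t)-\psi(\tau))\quad\text{for all }t\ge t_1.$$

*Proof.* The function $\Phi(\lambda)=\sup(\lambda\psi-L)$ is finite, and $\Phi(\lambda)/\lambda\to\infty$. Let $\tau=\tau(\lambda)$ attain the supremum within $1$. Then the second inequality holds, and $\tau\to\infty$ because $\lambda\tau\ge\Phi(\lambda)-1$.

Suppose the first inequality fails for all large $\lambda$. Then $\Phi(\lambda)\ge\lambda\tau/2$, and so $L(\tau)\le2\Phi(\lambda)^{9/10}$. Consequently
$$2\Phi(\lambda/2)\ge\Phi(\lambda)-1-L(\tau)\ge(1-3\lambda^{-1/10})\Phi(\lambda).$$
Iterating along $\lambda=2^j$ shows that $\Phi(2^j)/2^j$ is bounded, a contradiction. ∎

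## 7. Proof of Theorem 1

We use the original variables. In Case I, let $\mathcal M(r)$ be the set of solutions on $\overline{B_r}$ with $\|\nabla m\|_{C^{1,1/2}(B_r)}\le K_0+1-r$. In Case II, let $\mathcal M(r)=\{m_\Sigma\}$. For small $r$ put
$$\mathcal E(r)=\min_{m\in\mathcal M(r)}r^2\operatorname{Exc}(m,r).$$
The minimum exists by Arzelà–Ascoli. It is positive because $0$ is singular. By Proposition 9, Lemma 12 applies to $L(t)=-\log\mathcal E(e^{-t})$. All limits below are taken along the resulting sequence.

### Step 1: the range of scales

Put
$$E_0=\mathcal E(e^{-\tau}),\qquad M=\lambda\tau,\qquad T=\tau M^{-3/20},\qquad\omega=\tfrac1{20}\tau^{-3/2},$$
$$2W(t)=\lambda\psi'(\tau)(t-\tau)+\lambda\omega(t-\tau)^2,\qquad R_j=e^{-\tau+T-j/\lambda},\qquad r_-=e^{-\tau-T}.$$
Call a quantity *tame* if it is at most $E_0^{-o(1)}$. Call it *negligible* if it is $O(E_0^{1+c})$ for some fixed $c>0$, and write $\mathcal N$ for such quantities. A tame multiple of a negligible quantity is negligible.

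The numbers $\tau$, $\log\lambda$ and $\lambda T=M^{17/20}$ are all $o(L(\tau))$. So $\lambda$, $1/\omega$, $1/r_-$ and $e^{\lambda T}$ are tame. Also $1/\lambda\ll T\ll\tau$.

For $|t-\tau|\le T$, Lemma 12 gives $\mathcal E(e^{-t})\le E_0^{1-o(1)}$. On this interval $\psi''\ge4\omega$, and $\lambda\omega T^2\ge M^{1/5}/20$. Hence Lemma 12 also gives
$$e^{2W(t)}\mathcal E(e^{-t})\le CE_0\exp(-cM^{1/5})\qquad\text{for }T/2\le|t-\tau|\le T.\tag{14}$$

### Step 2: one reference surface for the whole range

We claim that some $m\in\mathcal M(R_1)$ satisfies
$$r^2\operatorname{Exc}(m,r)\le C\mathcal E(r)+\mathcal N\qquad(r_-\le r\le R_1).\tag{15}$$
In Case II take $m=m_\Sigma$.

In Case I apply Lemma 7 to a minimizer for $\mathcal E(R_0)$, with $E=E_0^{1-o(1)}$, and let $m$ be the new solution. It is defined on $B_{R_1}$, because $E^{\delta'}\ll1/\lambda$. It belongs to $\mathcal M(R_1)$, because $R_0^{-3/2}E^{9/20}\ll R_0-R_1$.

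On the good set we have $\vartheta=\theta$ and $|\nabla\vartheta|\le1$, and neither $\theta$ nor $F^u$ depends on the reference function. So for every $\tilde m\in\mathcal M(r)$, Lemma 5(1) bounds $|\nabla\vartheta|^2+G_+(f)$ there by a multiple of the density of $\bar e_{\tilde m}$. Also $|\theta|\le|U_{\tilde m}|$. Lemma 7 and Proposition 6(b),(c) now give (15).

Compare $m$ with $m_k$, where $R_1/2<r_k\le R_1$. Lemma 5(3) and the bounds on second derivatives give $|\nabla m|\le CR_1$ on $B_{R_1}$. Thus
$$|A-\mathrm{Id}|+|x||\nabla A|\le CR_1=o(\omega)\quad\text{on }B_{R_1}.\tag{16}$$

Apply Proposition 6 to $m$ at radius $R_1$, with $\beta=0$ and $E=E_0^{1-o(1)}$, and scale back. From now on $f$ denotes the resulting map, which is defined on a ball containing $B_{R_2}$. Up to tame factors, $\|f\|_{W^{1,2}}^2+\int G_+(f)$ is at most $E_0$, $\|f\|_{W^{1,\infty}}$ is at most $E_0^{2/5}$, and the thicknesses in $P_+$ are at most $E_0^{4/5}$.

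### Step 3: the phases in $P_+$ are negligible

Let $\varepsilon=E_0^{3/4}$. Let $\chi_0$ be a cutoff equal to $1$ on $B_{R_3}$, supported in $B_{R_2}$, with tame gradient. Put $g=\mathcal T_{\varepsilon\chi_0}f$.

By Lemma 10, no thickness increases, and $g$ contains no phase of $P_+$ over $B_{R_3}$. Moreover $|g-f|\le C\varepsilon$, and $\|\partial_e\iota g\|\le\|\partial_e\iota f\|+C\varepsilon|\nabla\chi_0|$ for every unit vector $e$. So the increase of $\int(Q+G_0)$ is negligible, as are the errors in (d).

Finally, $G_+(g)=(1+O(|g|))\sum_{P_+}q_i(x,m(x))\,\theta_i(g)$, and likewise for $f$. So the increase of $\int G_+$ outside $B_{R_3}$ is negligible. Therefore (d) gives
$$\int_{B_{R_3}}G_+(f)\le\mathcal N.\tag{17}$$

Put $w=\iota f$ and
$$\mathcal D(r)=r^{2-n}\int_{B_r}|\nabla w|^2+r^{-n}\int_{B_r}|w|^2.$$
By (8), (c), (15), (17) and Poincaré's inequality,
$$c\,\mathcal E(r)-\mathcal N\le\mathcal D(r)\le C\mathcal E(r)+\mathcal N\qquad(r_-\le r\le R_3).\tag{18}$$

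### Step 4: approximate stationarity

Let $\varphi$ and $X$ be supported in $B_{R_3}$, with tame $C^{1,1/2}$ norms. We claim that
$$|\mathcal S(\varphi,X)|\le C\int\big(|\varphi||w|^2+|X||w||\nabla w|\big)+\mathcal N.\tag{19}$$

Let $|\varepsilon|$ be a fixed positive power of $E_0$. The map $f_\varepsilon=(1+\varepsilon\varphi)\,f\circ(\mathrm{id}+\varepsilon X)$ takes values in the cone $\mathcal X$, so it is admissible in (d). Changing variables and using $A\in C^{1,1/2}$,
$$\int Q(\nabla f_\varepsilon)=\int Q(\nabla f)+\varepsilon\mathcal S(\varphi,X)+O\big(|\varepsilon|^{3/2}E_0^{1-o(1)}\big).$$
The change in $\int G_+$ is negligible by (17), and so is the cubic error. Also $\int|f_\varepsilon-f|^2\le\varepsilon^2E_0^{1-o(1)}$.

Since $\beta=0$, (7) in the original variables gives $|G_0(f_\varepsilon)-G_0(f)|\le C(|f|+|f_\varepsilon|)|f_\varepsilon-f|$. Integrating $\nabla f$ along the segments from $x$ to $x+\varepsilon X(x)$ and changing variables, we get
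$$\int|G_0(f_\varepsilon)-G_0(f)|\le C|\varepsilon|\int\big(|\varphi||f|^2+|X||f||\nabla f|\big)+\varepsilon^2E_0^{1-o(1)}.$$

The negligible terms above are $O(E_0^{1+c})$ with $c$ independent of $\varepsilon$. Take $\varepsilon=\pm E_0^{c/2}$ in (d) and divide by $|\varepsilon|$. This proves (19).

### Step 5: the contradiction

Choose $\chi(t)$ equal to $1$ for $r_-\le|x|\le R_4$ and supported in $e^{-1/\lambda}r_-<|x|<R_3$, with $|\chi^{(j)}|\le C\lambda^j$ for $j\le3$. By (16), Lemma 11 applies. Its test fields have tame $C^{1,1/2}$ norms, so (19) gives
$$|\mathcal S(\varphi,X)|\le CR_1^2\int_{\{\chi>0\}}e^{2W}\big(|x|^2|\nabla w|^2+\lambda^2|w|^2\big)\frac{dx}{|x|^n}+\mathcal N.$$
Since $R_1^2=o(\omega)$, the part over $\{\chi=1\}$ is absorbed by the left side of Lemma 11.

On each of the two transition annuli, $W$ varies by at most $1$. By (18) and (14), their total contribution is at most $C\lambda^3E_0\exp(-cM^{1/5})+\mathcal N$. As $\lambda^3/\omega\le CM^3$, we conclude that
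$$\int_{\{r_-\le|x|\le R_4\}}e^{2W}\big(|x|^2|\nabla w|^2+|w|^2\big)\frac{dx}{|x|^n}=o(E_0).$$

For $t\ge\tau$ we have $2W(t)\ge t-\tau$. So this integral bounds the contribution of $B_{e^{-\tau}}\setminus B_{r_-}$ to $\mathcal D(e^{-\tau})$. The contribution of $B_{r_-}$ is at most $e^{2W(\tau+T)}\mathcal D(r_-)$, which is $o(E_0)$ by (18) and (14).

Thus $\mathcal D(e^{-\tau})=o(E_0)$. But (18) gives $\mathcal D(e^{-\tau})\ge cE_0-\mathcal N$, a contradiction.

Hence the origin is regular. This holds at $\mathcal H^n$-almost every point of every $J_{ab}$, and (4) completes the proof of Theorem 1. ∎
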